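# Reversible quadratic centers have cyclicity two outside three triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The reversible quadratic centers form a projective plane of parameters. We prove that, outside three explicit open triangles and three points, the period annulus has cyclicity exactly two under quadratic perturbations. On the half-plane $a>-2$ this is the whole set on which Iliev conjectured the value two. We also prove that the cyclicity becomes exactly three on crossing the conjectured bifurcation line. As an application we bound the number of limit cycles in the whole plane for quadratic systems near a two-parameter family of double centers.

## 1. Results

The *cyclicity* of a period annulus is the largest number of limit cycles that bifurcate from a compact subset of it under small quadratic perturbations. Determining it for all quadratic centers is the infinitesimal Hilbert sixteenth problem in degree two. Żołądek [22] and Iliev [10] conjectured that it is always two or three.

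Up to an affine change of coordinates and a scaling of time, every reversible quadratic center is
$$\dot x=2y+ax^2+by^2,\qquad \dot y=-2x(1+\kappa y),\qquad \theta=(a:b:\kappa)\in\mathbb{RP}^2. \tag{1}$$
In the chart $\kappa=1$, $(a,b)$ are the parameters of Marín and Villadelprat [15]. Put
$$b_*(a)=-\frac{3a+2}{5},\qquad b_\flat(a)=\begin{cases}0,&-4<a<0,\\-a,&a<-4\text{ or }a\ge0.\end{cases}$$
Let $\Omega$ consist of the points $(a,b)$ with $a\ne-4$ and $b$ strictly between $b_*(a)$ and $b_\flat(a)$, together with the points $\kappa=0$, $-1<b/a<-3/5$. It is a union of three open projective triangles. Their bases lie on the line $b=b_*$ and are separated by
$$Q^+=(-4,2),\qquad Q^-=(-2/3,0),\qquad T=(1,-1).$$
Iliev's conjecture (see the diagram in [15, §1]) predicts cyclicity three at these points and on a certain open region, and two elsewhere. For $a>-2$ that region is exactly $\Omega$. For $a<-2$ it is a part of $\Omega$ cut off by a transcendental curve.

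**Previous results.** The problem is solved for Hamiltonian centers (see [9, 7, 4]) and, recently, for codimension-four centers [16]. The cyclicity at $Q^\pm$ and $T$ is three (see [10] and the account in [16]). The recent preprint [17] on uniform bounds for limit cycles asserts finiteness, not sharp values.

The reversible case is open in general [16]. Exact values are known for individual systems and for one-parameter families, mostly with elliptic level curves. Examples are parts of the lines $a=-4,-3,-\frac32,-\frac12,2$ [3, 11, 13, 5, 6] and the non-algebraic cases in [14, 2]. Shafer and Zegeling [19] found regions that produce three limit cycles. For $-2<a<0$, $a\neq-1$, $0<b<2$, Marín and Villadelprat [15] proved that the hemicycle bounding the annulus has cyclicity two, and presented this as evidence for the conjecture. I know of no earlier proof of the bound two for the annulus on an open set of parameters.

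**Theorem 1.** *If $\theta\notin\Omega\cup\{Q^+,Q^-,T\}$, the period annulus of (1) has cyclicity exactly two.*

This includes every reversible Lotka–Volterra center ($a+b=0$) other than $T$.

**Theorem 2.** *Let $a\notin\mathcal E:=\{-4,-2,-1,-\frac23,0,1,2\}$. If $(a,b)\in\Omega$ and $b$ is sufficiently close to $b_*(a)$, the period annulus has cyclicity exactly three.*

**Corollary 3.** *Let $-2<a<0$, $a\ne-1$, $0<b<2$ and $\min(b,2-b)>b_*(a)$. Every quadratic system sufficiently close to (1) has at most two limit cycles around each focus, and at most three in the whole plane. Three is attained if $a+b\le0$ or $a-b+2\le0$.*

I do not prove the conjecture on the rest of $\Omega$.

**Method.** The bifurcation functions are Abel transforms of elementary functions of the two turning points of an orbit. Comparing turning points goes back to the criteria in [12, 8]. The Abel transform does not preserve the Chebyshev property in general, but Section 3 shows that it does for (1), for all parameters. The resulting elementary problem is solved in Sections 4–6 by a Riccati comparison and a Schwarzian inequality. The latter uses the classical device of counting contacts with an algebraic curve.

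## 2. Bifurcation functions

Put $c=a/2$, $\phi=1+\kappa y$ and $\ell(y)=\int_0^y dy/\phi$. System (1) has the integrating factor $e^{a\ell}/\phi$ and the first integral
$$H=e^{a\ell}x^2+V(y),\qquad V'=e^{a\ell}y(2+by)/\phi,\quad V(0)=0.$$
The annulus consists of the ovals $H=h$, $0<h<h_{\max}$. Each meets $x=0$ at two points $u(h)<0<v(h)$. For a polynomial $P$ of degree at most two, define
$$\Psi_P(h)=\int_u^v e^{c\ell}\phi^{-2}P\,dy,\qquad \Psi_0'(h)=\int_u^v e^{-c\ell}\phi^{-2}dy,\quad\Psi_0(0)=0.$$
With $\zeta=e^{-c\ell}/\phi=e^{-(c+\kappa)\ell}$ we have
$$\Psi_P'=\Big[\frac{\zeta P}{y(2+by)}\Big]_u^v,\qquad \Psi_{y(2+by)}=-(c+\kappa)\Psi_0. \tag{2}$$
Let $\mathcal A\Psi(h)=\int_0^h\Psi(r)(h-r)^{-1/2}dr$ be the Abel transform, and put $I_P=\mathcal A\Psi_P$, $I_0=\mathcal A\Psi_0$. By Fubini's theorem,
$$I_P=\iint_{H<h}e^{a\ell}\phi^{-2}P\,dx\,dy,\qquad I_0=2\iint_{H<h}e^{a\ell}\phi^{-2}x^2\,dx\,dy.$$

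The next lemma is essentially in [10]. We include the argument because we need continuity in $\theta$.

**Lemma 4.** *For $\theta\ne Q^\pm,T$ there is a three-dimensional space $\mathcal B_\theta$ of analytic functions on $[0,h_{\max})$, depending analytically on $\theta$, with the following properties.*

1. *The cyclicity is at most the maximal number of zeros in $(0,h_{\max})$, counted with multiplicity, of a nonzero element. It is at least the maximal number of simple zeros.*
2. *$\mathcal B_\theta$ contains $I_0$ and all $I_P$. It equals $\{I_P\}$ if $(a+b)(a-\kappa)(a+2\kappa)\ne0$.*
3. *It has a basis of the form $h+\cdots$, $\ h^2+\cdots$, $\ (3a+5b+2\kappa)h^3+\gamma h^4+\cdots$, where $\gamma\neq0$ if $3a+5b+2\kappa=0$.*

*Proof.* Nearby systems have the normal form $\dot z=(\lambda+i)z+Az^2+Bz\bar z+C\bar z^2$. System (1) corresponds to $\lambda=0$ and
$$(A:B:C)=(a-b-2\kappa:2(a+b):a-b+2\kappa).$$
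We use Bautin's theorem [1] in the form given in [22]. The displacement function lies in the ideal generated by
$$\lambda,\quad \operatorname{Im}(AB),\quad \operatorname{Im}[(2A+\bar B)(A-2\bar B)\bar BC],\quad(|B|^2-|C|^2)\operatorname{Im}[(2A+\bar B)\bar B^2C],$$
and these generators multiply functions of exact orders $h,h^2,h^3,h^4$. The division is valid on every compact transversal segment [18, §4.3].

Since $\theta\ne T$, one of $A,B$ is nonzero, and a rotation keeps it real. Since $\theta\ne Q^\pm$, the ideal is then locally generated by
$$g_1=\lambda,\qquad g_2=\operatorname{Im}(AB),\qquad g_3=\operatorname{Re}(2A+B)\operatorname{Re}B\operatorname{Im}C.$$
Write the displacement as $\sum g_id_i$, and let $\mathcal B_\theta$ be the span of the $d_i$ at $\theta$. Assertion 3 follows from the list of generators. Assertion 1 follows on dividing the displacement by $|g|$, since $g=(g_1,g_2,g_3)$ takes every direction arbitrarily near $\theta$.

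If $(a+b)(a-\kappa)\ne0$, the $d_i$ are first Melnikov functions. By Green's formula, such a function is the integral over $\{H<h\}$ of $e^{a\ell}\phi^{-2}$ times a quadratic polynomial. The terms odd in $x$ integrate to zero. With (2), this gives $\mathcal B_\theta=\{I_P\}$ generically. The inclusions for other $\theta$ follow by continuity. ∎

Put $\mathcal S_\theta=\mathcal A^{-1}\mathcal B_\theta$. By Abel's formula $\mathcal A^{-1}I=\pi^{-1}\mathcal A(I')$, this space consists of functions $\sqrt h\times$ analytic and depends continuously on $\theta$.

## 3. Passing through the Abel transform

Fix $h_0\in(0,h_{\max})$. Let $\Psi_1$ and $I_1$ correspond to the polynomial $P_1=(y-u(h_0))(v(h_0)-y)$.

**Lemma 5.** *On $(0,h_0]$ the functions $I_0,I_1,I_0',I_1'$ and $(I_0/I_1)'$ are positive. Moreover $I_1''(h_0)<0<I_0''(h_0)$.*

*Proof.* By (2), $\Psi_1'/\Psi_0'$ is the sum over $y=u,v$ of
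$$\frac{\zeta(y)}{\Psi_0'}\cdot\frac{P_1(y)}{|y|(2+by)}.$$
The first factor is the reciprocal of $\int_0^{\ell(v)-\ell(u)}e^{\pm(c+\kappa)\tau}d\tau$, so it decreases with $h$. For $y=v$, the second factor is
$$\frac{y-u(h_0)}{y}\cdot\frac{v(h_0)-y}{2+by},$$
a product of two positive decreasing functions. The case $y=u$ is symmetric. Hence $F=\Psi_1'/\Psi_0'$ decreases on $(0,h_0]$, and $F(h_0)=0$.

We have $I_i=2\int_0^h\Psi_i'(r)(h-r)^{1/2}dr$ and $I_i'=\mathcal A\Psi_i'$, so these are positive. Also
$$I_1'I_0-I_1I_0'=\int_0^h\!\!\int_0^h\frac{\Psi_0'(r)\Psi_0'(\tilde r)\,(F(r)-F(\tilde r))(r-\tilde r)}{\sqrt{(h-r)(h-\tilde r)}}\,dr\,d\tilde r<0.$$
Since $\Psi_0'$ increases from $0$, we get $I_0''=\mathcal A\Psi_0''>0$.

If $f$ vanishes to order $k$ at $h_0$, the first $k$ derivatives of $\mathcal Af$ at $h_0$ may be computed under the integral sign. Indeed, the part of the integral over $(h_0,h)$ is $O((h-h_0)^{k+1/2})$, and dominated convergence applies to the rest. Thus
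$$I_1''(h_0)=-\tfrac12\int_0^{h_0}\Psi_1'(r)(h_0-r)^{-3/2}dr<0.\qquad∎$$

**Proposition 6.** *Suppose that the following holds.*

$(P_{h_0})$ *There is a nonzero $G\in\mathcal S_\theta$ with $G\ge0$ on $(0,h_0)$ and $G(h_0)=G'(h_0)=0$.*

*Then the Wronskian of $\mathcal B_\theta$ does not vanish at $h_0$.*

*Proof.* Suppose it vanishes. By Lemma 5 the functionals $I(h_0)$ and $I'(h_0)$ are independent on $\mathcal B_\theta$. So there are $\alpha,\beta$ with
$$I''(h_0)=\alpha I'(h_0)-\beta I(h_0)\qquad\text{for all }I\in\mathcal B_\theta.$$
Applying this to $I_0$ and $I_1$ gives $\alpha I_1'/I_1<\beta<\alpha I_0'/I_0$ at $h_0$. By Lemma 5, $\alpha>0$ and $\beta>0$.

For $I=\mathcal AG$, differentiation under the integral sign gives $I>0$, $I'<0$ and $I''>0$ at $h_0$. This contradicts the relation. ∎

Dividing by $I_1$, taking $I_0/I_1$ as coordinate and applying Rolle's theorem twice, we also get:

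**(R)** If the Wronskian of $\mathcal B_\theta$ has $k$ zeros on $(0,h_{\max})$, every nonzero element has at most $k+2$. Zeros are counted with multiplicity.

## 4. The elementary problem

In Sections 4–6 we take $\kappa=1$, $a\notin\mathcal E$ and $a+b\ne0$. We translate $y$ so that the center is at $y=1$. Then
$$V=\text{const}+y^a(l_0+l_1y+l_2y^2),\qquad l_0=\frac{b-2}a,\quad l_1=\frac{2(1-b)}{a+1},\quad l_2=\frac b{a+2},$$
and $\mathcal S_\theta$ is spanned by $Y_{c-1},Y_c,Y_{c+1}$, where $Y_k=(v^k-u^k)/k$. Put $n=2c+1$. The relation $V(u)=V(v)$ is a linear relation among $Y_{n-1},Y_n,Y_{n+1}$.

Write $u=e^{\rho-t}$ and $v=e^{\rho+t}$. The variable $t>0$ increases with $h$. In these three sections, primes on functions of $t$ denote $d/dt$. Since $u$ decreases and $v$ increases, $\sigma=\rho'\in(-1,1)$.

### Notation

For real $k$, set
$$K_k=\frac{\sinh kt}{\sinh t},\quad E_k=k\coth kt,\quad D_k=E_k-E_1=\frac{K_k'}{K_k},\quad R_k=\frac{k^2-1}{D_k},\quad\Gamma_k=\frac{K_k^2-1}{D_k}.$$
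The function $E_k$ is strictly convex in $k$, with $|\partial_kE_k|<1$. By its partial fraction expansion it is increasing and concave in $k^2$. The function $K_k^2$ is increasing and convex in $k^2$. Hence $R_k>1$ and $\Gamma_k>0$, and both increase with $|k|$.

Put
$$U=K_n,\quad M=K_c^2,\quad N=\frac1M-1,\quad\psi=R_n-3E_1,\quad\chi=3E_c-R_c.$$
Note that $M+U=K_{c+1}^2$. From $E_k'=k^2-E_k^2$ we obtain
$$\frac{U''}{U'}=E_1+\psi,\qquad \frac{N''}{N'}=E_1-\chi,$$
$$\psi'=n^2-4-4E_1\psi-\psi^2,\qquad \chi'=4c^2-1-4E_c\chi+\chi^2. \tag{3}$$
Near $0$, $\psi\sim(n^2-4)t/5$ and $\chi\sim(4c^2-1)t/5$. By (3), both keep these signs for all $t>0$.

### The curvature

Let
$$s=e^{-\rho}\frac{\sinh ct}{\sinh(c+1)t},\qquad j=\frac{s'}s=-\sigma-(E_{c+1}-E_c).$$
Then $\mathcal S_\theta=Y_{c+1}\cdot\operatorname{span}\{1,s,s^2N\}$. Expanding $V$ at the center gives $j\sim(a+b)t/3$, so $s$ is not constant. The relation $V(u)=V(v)$ becomes
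$$U=\frac{l_2-l_0s^2}{l_0s^2+l_1s+l_2}.$$
As $U'\neq0$, it follows that $j\ne0$. With $m=(l_0s^2+l_2)/(l_0s^2-l_2)$, we get
$$sU_s=U(U+m),\qquad sm_s=1-m^2,\qquad j=\frac{D_n}{U+m},\qquad \frac{j'}j=\frac{U''}{U'}-3Uj+\Gamma_nj^2. \tag{4}$$
Since $\Gamma_c=2N/N'$,
$$\frac{d^2(s^2N)}{ds^2}=\frac{N'}{j^2}\Big(\frac{N''}{N'}+3j+\Gamma_cj^2-\frac{j'}j\Big)=\frac{N'D_n}{j^2}\,\Delta(t,z), \tag{5}$$
where
$$\Delta(t,z)=3(z-p)-qz^2,\qquad z=\frac{(1+U)j}{D_n},\qquad p=\frac{\psi+\chi}{3D_n},\qquad q=\frac{(\Gamma_n-\Gamma_c)D_n}{(1+U)^2}.$$
The functions $z,p,q$ are analytic in $t^2$ at $0$, with
$$z(0)=\frac{a+b}a,\qquad p(0)=z_*:=\frac{2c-1}{5c},\qquad q(0)=0.$$
For $t>0$, $q$ has the sign of $c(3c+1)$. By (4),
$$z'=D_n\,z(1-z)(1+\beta),\qquad \beta=\frac{U+(1-U)z}{1+U}. \tag{6}$$

Thus $b$ enters only as the initial value of (6). The value $b=b_*$ gives $z(0)=z_*$. The value $b=b_\flat$ gives a constant solution $z_\flat$, equal to $1$ for $-2<c<0$ and to $0$ otherwise. Put
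$$\epsilon=\operatorname{sign}(z_*-z_\flat).$$
So $\epsilon=1$ for $c<-2$, for $-\frac13<c<0$ and for $c>\frac12$, and $\epsilon=-1$ otherwise.

### Varying the exponent

For an arbitrary function $\rho(t)$, the Wronskian of $Y_{k-1},Y_k,Y_{k+1}$ with respect to $t$ has the form
$$W_k=Y_{k-1}Y_kY_{k+1}\,(E_{k+1}-2E_k+E_{k-1})\,\big(\mathcal G_k(t,\sigma)-\sigma'\big).$$
The factors before the last are positive. The equation $W_n=0$ is the last equation of (4). The equation $W_c=0$ is the vanishing of the bracket in (5). Subtracting them gives
$$\mathcal G_n-\mathcal G_c=jD_n\Delta=\frac{D_n^2}{1+U}\,z\,\Delta. \tag{7}$$
Here $1+U$ has the sign of $c+1=n-c$.

Let $Z(t)$ be the interval of values of $z$ corresponding to $\sigma\in[-1,1]$. It contains $0$ in its interior.

**Lemma 7.** *For each $t>0$, $\Delta(t,\cdot)$ has exactly one zero $z_1(t)$ in $Z(t)$. This zero is interior, and on $Z(t)$ the function $\Delta$ has the sign of $z-z_1(t)$.*

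*Proof.* Take $\sigma=1$. A combination $\int_u^vg\,dy/y$ of $Y_{k-1},Y_k,Y_{k+1}$ has a double zero at $t$ when $g=y^{k-1}(v-y)(y_0-y)$, with $y_0$ chosen to make the integral vanish. The zero is triple when $4vg_y(v)=\sigma'g(u)$. Hence
$$\mathcal G_k(t,1)=\frac{4u}{v-u}\Big(\frac vu\Big)^k\frac{\int_u^vy^{k-2}(v-y)^2\,dy}{\int_u^vy^{k-2}(v-y)(y-u)\,dy}.$$
Its logarithmic derivative in $k$ is $\log(v/u)$ plus a difference of two means of $\log y$ over $[u,v]$. This is positive.

The symmetry $y\mapsto1/y$ gives $\mathcal G_k(t,-1)=-\mathcal G_{-k}(t,1)$, which therefore also increases with $k$. By (7), $z\Delta>0$ at both ends of $Z(t)$. Since $\Delta$ is quadratic in $z$, the lemma follows. ∎

**Lemma 8.** *Let $\nu\notin\{0,\pm1,-2,-\frac12\}$. Along the curve $Y_\nu=Y_{\nu+1}$, on which $\sigma=E_\nu-E_{\nu+1}$, the Wronskian $W_k$ has the sign of $(k-\nu)(k-\nu-1)(k-2\nu-1)$.*

*Proof.* Fix $t$. Expanding the determinant gives
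$$k(k^2-1)e^{-3k\rho}W_k=2(1+\sigma)^3e^{3kt}+P_+(k)e^{kt}+P_-(k)e^{-kt}+2(1-\sigma)^3e^{-3kt},$$
with $\deg P_\pm\le2$. The cubic terms cancel because two of the three leading columns coincide. By Rolle's theorem, this exponential polynomial has at most seven real zeros, counted with multiplicity. It is positive near $\pm\infty$, so it has at most six.

It vanishes at $k=0,\pm1$. It also vanishes at $k=\nu,\nu+1,2\nu+1$, because $y^\nu/\nu-y^{\nu+1}/(\nu+1)$ and its square take equal values at $u$ and $v$. These six zeros are therefore simple, and there are no others. ∎

We deduce that
$$\epsilon\,\Delta(t,z_\flat)<0\qquad(t>0,\ a\ne-\tfrac12). \tag{8}$$
If $z_\flat=0$, this holds because $D_n>0$ and both $\psi$ and $\chi$ have sign $\epsilon$. If $z_\flat=1$, use Lemma 8 with $\nu=2c$ and $k=c$. On that curve $\sigma'=\mathcal G_n$, so (7) shows that $\Delta(t,1)$ has the sign of $c(3c+1)$, which is $-\epsilon$.

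The main inequality is the following.

**Proposition 9.**

(a) *For $b=b_*$, we have $\epsilon\Delta(t,z(t))>0$ on the whole annulus.*

(b) *Given a small $t_0>0$, the same inequality holds for all $t\ge t_0$ in the annulus whenever $b$ is sufficiently close to $b_*$.*

### Proof of Theorem 1, assuming Proposition 9

First take $(a,b)\notin\overline\Omega$ with $a\notin\mathcal E\cup\{-\frac12\}$ and $a+b\ne0$. Then $z(0)$ lies outside the segment between $z_\flat$ and $z_*$. Solutions of (6) do not cross.

If $z(0)$ lies beyond $z_\flat$, then (8) and Lemma 7 give $\epsilon\Delta<0$ throughout.

If $z(0)$ lies beyond $z_*$, Proposition 9(a) and Lemma 7 give $\epsilon\Delta>0$ as long as the annulus for $b_*$ continues. That annulus can end at finite $t$ only at a critical point of $V$, where $\sigma\to\pm1$. Its solution then reaches the end of $Z(t)$ at which $\epsilon\Delta>0$. Our solution is trapped between it and that end, so our annulus ends no later.

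By (5), $s^2N$ is strictly convex or strictly concave in $s$. Subtracting a tangent line gives $(P_{h_0})$ for every $h_0$.

Every $\theta\notin\Omega\cup\{Q^\pm,T\}$ is a limit of such parameters. Property $(P_{h_0})$ passes to the limit: normalize $G$ in the continuous family $\mathcal S_\theta$ and take a convergent subsequence. By Proposition 6 and (R), every nonzero element of $\mathcal B_\theta$ has at most two zeros. Two distinct zeros can be prescribed, and they are then simple. Lemma 4 completes the proof. ∎

## 5. Proof of Proposition 9 for $-1<c<0$

Here $|U|<1$, $D_n<0$, $-1<D_c<0$ and $z>0$. Also $-q$ has sign $\epsilon$, so it suffices to prove $\epsilon(z-p)>0$.

Put $r=D_c/D_n>0$, so that $r(0)=(c-1)/(4c)$. Equations (3), together with $D_k'/D_k=R_k-E_k-E_1$, give
$$3p'=5(z_*-p)R_n+3p(1-p)D_n+4(p-r)\chi,\qquad r'=rD_n(1+2r-3p).$$
Combining the first equation with (6),
$$3(z-p)'+\lambda(z-p)=\Sigma,\qquad \Sigma:=5(z-z_*)R_n+3z(1-z)\beta D_n-4(z-r)\chi, \tag{9}$$
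where $\lambda=5R_n-3(1-z-p)D_n-4\chi=15/t+O(t)$. Take $b=b_*$.

**The case $-1<c<-\frac12$.** Here $\epsilon=-1$ and $\frac35<z_*<\frac45$, so $\beta(0)>0$. By (6), the derivative of $U+(1-U)z$ is a multiple of $\beta$. Hence $\beta$ stays positive and $z<z_*$.

Since $|n|<|c|$, we have $r=r(0)R_n/R_c<r(0)<z_*$. Also $0<\chi<1$, because at $\chi=1$ equation (3) gives $\chi'=4(c^2-E_c)<0$. Therefore
$$\Sigma<(z_*-z)(4\chi-5R_n)<0,$$
and (9) gives $z<p$.

**The case $-\frac12<c<0$.** Here $U>0$, $\beta>0$ and $\psi,\chi<0$. By (3), $|\chi|<1$. Also $|\psi|>|\chi|$. This holds to first order at $t=0$, and if both were equal to some $\tau$, then
$$(|\psi|-|\chi|)'=2-4c+4D_c\tau+2\tau^2>0.$$

Normalize by $1-z_*$, which has sign $-\epsilon$:
$$\hat z=\frac{1-z}{1-z_*},\qquad\hat p=\frac{1-p}{1-z_*},\qquad\hat r=\frac{1-r}{1-z_*}.$$
The initial values are $1,1,\frac54$, and
$$\hat z'=|D_n|z(1+\beta)\hat z,\qquad \hat r'=|D_n|r(3\hat p-2\hat r).$$
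In particular $\hat z>1$. We claim that for $t>0$,
$$4\hat r<5\hat z\qquad\text{and}\qquad\hat p<\hat z. \tag{10}$$
The second inequality is the one required.

Consider a point where both inequalities hold weakly. If the first is an equality, then $4r=5z-1$, and
$$(4\hat r-5\hat z)'\le|D_n|\hat z(2r-5z)<0.$$
If the second is an equality, then $3z|D_n|=|\psi|+|\chi|$, and (9) gives
$$3(\hat z-\hat p)'=\frac{\Sigma}{z_*-1}\ \ge\ 5(\hat z-1)R_n+\hat z\big(\beta(|\psi|+|\chi|)-|\chi|\big).$$
When $z\ge\frac12$ we have $\beta\ge\frac12$, so the right side is positive. When $z<\frac12$ we have $\frac45<z_*<1$ and $\hat z>\frac52$. The right side is again positive, because $R_n>1>|\chi|$.

At $t=0$ both inequalities are equalities, and the same two estimates are strict at order $t$. By (9), $z-p=At^2+\cdots$ gives $\Sigma=21At+\cdots$. Hence (10) holds for small $t>0$, and the estimates exclude a first failure.

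This proves (a). The conditions propagated above are $\beta>0$, $\epsilon(z-z_*)>0$, $\epsilon(z-p)>0$ and, in the second case, (10). They are open conditions at $t=t_0$, and the propagation works for any solution of (6). This proves (b). ∎

## 6. Proof of Proposition 9 for $c>0$ and $c<-1$

Here $D_n>0$, $|U|>1$ increases, and $U$ and $U'$ have the sign of $c+1$. Also $\epsilon=\operatorname{sign}\big((2c-1)(c+2)\big)$.

Write $\{f;x\}=f_{xxx}/f_x-\frac32(f_{xx}/f_x)^2$ for the Schwarzian derivative, and put $S=\{M;U\}=\{N;U\}$.

**Lemma 10.** *$\epsilon S>0$ for all $t\ge0$.*

*Proof.* **Step 1: a differential equation.** Let $\vartheta=\sinh ct\,\sinh(c+1)t/\sinh t>0$. The addition formulas give
$$\vartheta U'=cU(U-1)-(U+n)M,\qquad \vartheta M'=-M\big((1-c)U-1-c+2M\big).$$
So $M(U)$ solves $\Theta[M]=0$, where
$$\Theta[f]=f_U\big(cU(U-1)-(U+n)f\big)+f\big((1-c)U-1-c+2f\big).$$
At $t=0$ we have $M=c^2+\sum m_i(U-n)^i$. The definitions give $m_1$, and the equation then gives $m_2$ and $m_3$:
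$$m_1=\frac{c(c-1)}{2n},\qquad m_2=-\frac{(c-1)(c+2)}{20n^2},\qquad m_3=-\frac{3(3c+1)(3c+2)}{70nc(c+1)}\,m_2.$$
Thus
$$S(0)=\frac{3(2c-1)(c+2)(5c+4)}{175c^2n^2(c+1)},$$
which has sign $\epsilon$.

We need two further facts. First, $M_{UU}$ always has the sign of $(1-c)(c+2)$. This holds at $t=0$. At a zero of $M_{UU}$, differentiating the equation twice gives $\vartheta(M_{UU})'=-2M_U(1+M_U)$. This has the same sign, because $M=K_c^2$ and $M+U=K_{c+1}^2$. So there is no first zero.

Second, $M-UM_U>0$, because $|U|/M=|K_{c+1}^2/K_c^2-1|$ has positive derivative.

**Step 2: the osculating Möbius function.** At time $t$ it is
$$f_t(X)=\mu-\frac{M_U\,\xi^2}{X-X_0},\qquad \xi=U-X_0=-\frac{2M_U}{M_{UU}},\qquad\mu=M+\xi M_U.$$
Direct differentiation gives
$$\partial_tf_t(X)=\tfrac12SU'(X-U)^2\,\partial_Xf_t(X),\qquad X_0'=-\tfrac12SU'\xi^2,\qquad\mu'=-M_UX_0'. \tag{11}$$

Suppose that $t_1$ is the first zero of $S$. Put $U_1=U(t_1)$, $f=f_{t_1}$ and $\delta=M-f$. Then
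$$F(X)=(X-X_0)^3\,\Theta[f](X)$$
is a polynomial of degree at most four. Its $X^4$ coefficient is $(1-c)\mu$, and $F(X_0)=M_U^2\xi^4(X_0+n)$. It has a triple root at $U_1$, since $\delta$ vanishes there to order at least four. It is not identically zero, since otherwise $M=f$ and $S\equiv0$.

Near any zero of $\delta$ with $t>0$, we have $\Theta[f]=-\vartheta\delta'+O(\delta)$. Together with (11), this shows that just before $t_1$,
$$\operatorname{sign}\Theta[f]=\operatorname{sign}\delta=-\epsilon\operatorname{sign}M'=-\epsilon\operatorname{sign}(c^2-1). \tag{12}$$

**Step 3: the fourth root.** Move from $U_1$ toward $n$. Stop at the first zero of $\delta$, at the pole $X_0$, or at $n$, whichever comes first. We show that we meet a root $U_2\ne U_1$ of $\Theta[f]$.

If we stop at an interior zero of $\delta$, then next to it $\Theta[f]$ has the sign of $-\delta$. By (12), we have passed a root.

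If we stop at $n$, then
$$\Theta[f](n)=-2\delta(n)\,\big(f(n)-nf_X(n)\big).$$
So it is enough that $f(n)-nf_X(n)>0$. We check this, and deal with the pole, in two cases.

- *$M$ is convex, that is, $-2<c<1$.* Then $f-Xf_X$ is positive at $U_1$ and increases as we move toward $n$. The pole can be met only if $M$ decreases with $t$, that is, if $0<c<1$. In that case $\delta\to-\infty$ and $\Theta[f]\to+\infty$ at the pole, so again we have passed a root.
- *$M$ is concave, that is, $c>1$ or $c<-2$.* Then $M'>0$, and $S>0$ before $t_1$. At $t=0$ the pole lies on the side of $n$ opposite to $U_1$, and by (11) it moves further away. Also by (11), $\partial_tf_t$ is positive and decreasing in $|X|$ between $n$ and $U(t)$. Hence $f_t(n)-n\,\partial_Xf_t(n)$ increases from its initial value $c(c+1)/2>0$.

Therefore
$$F=(1-c)\mu\,(X-U_1)^3(X-U_2). \tag{13}$$

**Step 4: the contradiction.** Computing $N_{UU}/N_U$ in two ways gives $\mu/\xi=M(\psi+\chi)/(2U')$.

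If $c>0$ or $c<-2$, then $\psi+\chi$ has sign $\epsilon$. By (13), just before $t_1$ the function $\Theta[f]$ has the sign of $(c-1)\mu/\xi$, which is $\epsilon\operatorname{sign}(c^2-1)$. This contradicts (12).

Now let $-2<c<-1$. Then $-1<M_U<0$ and $X_0<U_1<U_2\le n<0$. Evaluating (13) at $X_0$ gives
$$(1-c)\mu=M_U^2\,\frac{U_1-X_0}{U_2-X_0}\,(X_0+n)>X_0+n.$$
Thus $\Lambda:=(1-c)\mu-X_0-n$ is positive at $t_1$.

By convexity, $|M_U|\ge|m_1|>\frac34$, so $(1-c)|M_U|>\frac32$. Before $t_1$ we have $X_0'<0$ by (11), and hence
$$\Lambda'=\big((1-c)|M_U|-1\big)X_0'<0.$$
Finally, $\xi(0)=10cn/(c+2)>10cn$ and $|n|>|c|>1$. Hence
$$\Lambda(0)=(1-c)c^2-2n-\big((1-c)|m_1|-1\big)\xi(0)<3c^2+2|n|-5cn<0.$$
This is a contradiction. ∎

### The direction in which $\Delta$ crosses zero

Put $w=1/s$. The left side of (5) equals $w^2N_{ww}-2wN_w+2N$, and its $w$-derivative is $w^2N_{www}$. At a zero of $\Delta(t,z(t))$ we therefore have
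$$\frac{wN_{ww}}{N_w}=2+\Gamma_cj,\qquad \frac{d\Delta}{dt}=\frac{j^2}{D_n}\cdot\frac{w^2N_{www}}{N_w}.$$
From (4),
$$w^2\{U;w\}=-\tfrac32\,\Xi,\qquad \Xi:=\frac{(1-m^2)(U^2+2mU+1)}{(U+m)^2}.$$
The chain rule for Schwarzians now gives, at such a zero,
$$\frac{w^2N_{www}}{N_w}=S\,U^2(U+m)^2+\tfrac32\big[(2+\Gamma_cj)^2-\Xi\big]. \tag{14}$$
We show that, for $b$ equal or close to $b_*$, the bracket is zero or has sign $\epsilon$.

**The cases $c>\frac12$ and $c<-2$.** Substituting the expressions of $U$ and $m$ in $s$ shows that $-\Xi$ has the sign of $l_0l_2(l_1^2-4l_0l_2)$. This is the sign of $b(b-2)(a+b)(a+2-b)$, which is positive at $b=b_*$. So the bracket is positive.

**The case $0<c<\frac12$.** Here $j<0$, $U>1$ and $\Gamma_c<\Gamma_n$. With $g=-\Gamma_nj=-(U^2-1)/(U+m)>0$,
$$\Xi=\frac{\big((U+g)^2-1\big)(2U+g)}g>(2+g)^2\ge(2+\Gamma_cj)^2.$$

**The case $-2<c<-1$.** Put $\omega=-U>1$. Since $l_0l_2<0$, we have $|m|<1$ and $j<0$. We prove three bounds at a zero of $\Delta$.

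(i) $2+\Gamma_cj>0$.

Apply Lemma 8 with $\nu=c-1$ and $k=n$. On that curve $\sigma'=\mathcal G_c$ and $j=-N'/N=-2/\Gamma_c$. The lemma gives $\mathcal G_n<\mathcal G_c$, so by (7), $\Delta>0$ at this value of $j$. Since $z$ is a decreasing function of $j$, Lemma 7 gives (i).

(ii) $2+\Gamma_cj<\dfrac{2(1-m)}{\omega-m}$.

Indeed,
$$-\frac{N}{1+1/U}=1+\frac{K_{c+1}^2}{K_c^2\,(\omega-1)}$$
decreases. Thus $2/\Gamma_c=N'/N<D_n/(\omega-1)$. Now use $j=-D_n/(\omega-m)$.

(iii) $2+\Gamma_cj<(1+m)\Big(\dfrac{\omega-1}{\omega+1}+\dfrac{1-m}{\omega-m}\Big)$.

The function $N_{UU}/N_U-2/(1-U)$ starts at $4(c+2)/(5cn)>0$. At a zero its derivative would be $SU'>0$, so it stays positive. This says $3p>2\omega/(\omega+1)$. The equation $\Delta=0$ reads
$$2+\Gamma_cj=3\omega-1-\frac{\omega^2-1}{\omega-m}-3p(\omega-m),$$
and (iii) follows.

By (i) we may multiply (ii) and (iii). Using $2/(\omega+1)<1$, we get
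$$(2+\Gamma_cj)^2<\frac{1-m^2}{(\omega-m)^2}\big[(\omega-1)^2+(\omega+1)(1-m)\big]<\frac{1-m^2}{(\omega-m)^2}\big[(\omega-1)^2+2\omega(1-m)\big]=\Xi.$$

By Lemma 10, the right side of (14) therefore has sign $\epsilon$ in every case. So $\epsilon\Delta$ has positive derivative at each of its zeros.

For $b=b_*$ the same holds at $t=0$, with $t^2$ as the variable. There $S(0)\ne0$, the estimates of the bracket hold weakly, and (i) becomes $4(c+2)/5>0$. Hence $\epsilon\Delta$ leaves zero positively and cannot return. This proves (a).

For $b$ near $b_*$ we have $\epsilon\Delta>0$ at $t_0$, and again it cannot return to zero. This proves (b). ∎

## 7. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** Let $\mathcal W$ be the Wronskian of $h^{-1}\mathcal B_\theta$. By Lemma 4(3),
$$\mathcal W=2(3a+5b+2)(1+O(h))+6\gamma h+O(h^2).$$
So there is $t_1>0$ such that, for $b$ near $b_*$ on one side, $\mathcal W$ has exactly one zero in $0<t\le t_1$, and this zero is simple. By the proof of Theorem 1, that side is the side of $\Omega$.

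Let $L(t)=d(s^2N)/ds$. By Proposition 9(a), $L$ is strictly monotone for $b=b_*$; say it increases. For $b$ near $b_*$, continuity gives $L(t)<L(t_1)$ for $t\le t_1/2$. Proposition 9(b) shows that $L$ increases for $t\ge t_1/2$.

Hence $L(t)<L(t_2)$ whenever $t<t_2$ and $t_2\ge t_1$. The part of the graph of $s^2N$ before $t_2$ therefore lies on one side of its tangent at $t_2$. By Proposition 6, $\mathcal W\ne0$ for $t\ge t_1$.

By (R), every nonzero element of $\mathcal B_\theta$ has at most three zeros. The simple zero of $\mathcal W$ is an ordinary inflection of the plane curve defined by $\mathcal B_\theta$, so three simple zeros occur near it. Lemma 4 completes the proof. ∎

**Proof of Corollary 3.** We use the coordinates of (1), in which the annulus fills $y>-1$ apart from the center. The proof that $I_0/I_1$ increases works on the whole annulus with $P_1=1+y$. By Lemma 4(3), $\mathcal W(0)\ne0$. Hence every nonzero element of $h^{-1}\mathcal B_\theta$ has at most two zeros on some open interval $J\supset[0,h_{\max})$.

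By [15, Lemma 3.1 and Theorem 3.5], the limit cycles near the hemicycle are the small positive zeros $\tau$ of
$$\sum_{i=1}^3k_i\,\tau^{\lambda_i}(\kappa_i+o(1)),\qquad0=\lambda_1<\lambda_2<\lambda_3,\quad\kappa_i>0.$$
Here $k_1,k_2,k_3$ generate the ideal of the center variety. At these parameters this is the ideal $(g_1,g_2,g_3)$ of Lemma 4. The remainders are uniform in the parameters and remain $o(1)$ under powers of $\tau\partial_\tau$. Division by the $k_i$ thus gives a basis $e_1,e_2,e_3$ of $h^{-1}\mathcal B_\theta$ with $e_3=o(e_2)$ and $e_2=o(e_1)$ as $h\to h_{\max}$.

We claim that $e_3$ has no zero in $J$, and that a nonzero $f\in\langle e_2,e_3\rangle$ has at most one. Adding a small multiple of a dominant function, with a suitable sign, creates a zero near $h_{\max}$. So $e_3$ cannot have a simple zero, and $f$ cannot have two simple zeros.

Suppose $f$ has a double zero, and take $\tilde f$ with a simple zero at the same point. If $f=o(\tilde f)$, a small perturbation of $f$ by $\tilde f$ has three zeros. Otherwise $f,\tilde f$ span $\langle e_2,e_3\rangle$, and $e_3$ has a simple zero. Both are impossible, which proves the claim.

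Take a sequence of perturbations tending to (1), with $k/|k|$ convergent. Let $i$ be the index of the first nonzero coordinate of the limit. Dividing and differentiating as in [15, proof of Theorem B], at most $i-1$ limit cycles tend to the hemicycle. By the claim, at most $3-i$ tend to periodic orbits or to the center. So at most two surround this focus.

The symmetry $b\mapsto2-b$ of [15, Lemma 4.1] gives the same bound for the other focus, and there are no other finite singular points. A quadratic system with two foci has at most one limit cycle around one of them [21, 20]. The total is therefore at most three. Three is attained in the stated range by [15, Theorem C]. ∎
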